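# Weibel's K-dimension conjecture for finite noncommutative algebras and PI rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weibel's vanishing and regularity statements, and a cdh formula for the lowest K-group, with coefficients in an arbitrary finite noncommutative algebra. No smoothness, flatness or Noetherian hypothesis is needed. We deduce Weibel's conjecture for all Noetherian rings satisfying a polynomial identity, and for group rings of Farrell–Jones groups.

## 1. Known and new results

K-theory is nonconnective throughout. A ring $A$ has property $(W_d)$ if

- $K_{-n}(A)=0$ for $n>d$, and
- $K_{-n}(A)\to K_{-n}(A[t_1,\dots,t_r])$ is bijective for all $n\ge d$ and all $r$.

We use the same terminology for schemes, and for schemes with a sheaf of algebras.

### Previous results

Cortiñas, Haesemeyer, Schlichting and Weibel [CHSW] proved $(W_d)$ and the formula $K_{-d}(X)\cong H^d_{\rm cdh}(X,\mathbb Z)$ for $d$-dimensional schemes essentially of finite type over a field of characteristic zero. The strongest extensions I know in the present direction are these.

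- Kerz, Strunk and Tamme [KST, Thm. B, Cor. D] proved both statements for all Noetherian schemes of dimension $d$.
- Kelly, Saito and Tamme [KeST, Thm. B] proved $(W_d)$ for quasi-compact quasi-separated (qcqs) schemes, and spectral schemes, of valuative dimension $d$. Kelly [Ke] showed that valuative dimension cannot be replaced there by Krull dimension.
- Stapleton [St] proved the vanishing statement over a Noetherian scheme with coefficients in a *smooth and proper* connective dg algebra. Sadhu [Sa] studies the Azumaya case further, including homotopy invariance.

Smoothness and properness exclude most orders, and exclude group algebras of finite groups whose order is not invertible. For such algebras the classical results concern bases of dimension at most one [Ba, Ch. XII], [Ca].

### New results

Let $R$ be a commutative ring. An $R$-algebra is *finite* if it is finitely generated as an $R$-module. It is *ind-finite* if it is a filtered union of finite subalgebras. Both properties pass to quotients and base changes.

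Let $X$ be qcqs and let $\mathcal A$ be a connective quasi-coherent dg algebra on $X$, for example an ordinary quasi-coherent sheaf of algebras. Call $\mathcal A$ *ind-finite* if $\pi_0\mathcal A$ is ind-finite on the members of some affine open cover. For a qcqs $X$-scheme $Y$, let $K(Y,\mathcal A)$ be the K-theory of perfect modules over the derived pullback of $\mathcal A$.

**Theorem A.** *Let $X$ be a qcqs scheme of valuative dimension at most $d$, for instance a Noetherian scheme of dimension at most $d$. Let $\mathcal A$ be ind-finite.*

1. *$(X,\mathcal A)$ has property $(W_d)$.*
2. *$K_{-d}(X,\mathcal A)\cong H^d_{\rm cdh}(X,\mathcal K_0^{\mathcal A})$, where $\mathcal K_0^{\mathcal A}$ is the cdh sheafification of $Y\mapsto K_0(Y,\mathcal A)$.*

For $\mathcal A=\mathcal O_X$ we have $\mathcal K_0^{\mathcal A}=\mathbb Z$, and we recover the results for schemes quoted above. Theorem A also removes smoothness from Stapleton's theorem and replaces properness by a finiteness condition on $\pi_0$.

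The next theorem needs no commutative base. A *PI ring* is a ring satisfying a monic polynomial identity. Its dimension $\dim A$ is the supremum of the lengths of chains of prime ideals.

**Theorem B.** *Let $A$ be a PI ring with $\dim A\le d$. Suppose that $A$ is left or right Noetherian, or that it is a finitely generated algebra over a commutative Noetherian ring. Then $A$ has property $(W_d)$.*

Such rings need not be finite over their centres. Theorem 7 below gives a version for all PI rings.

**Theorem C.** *Let $R$ be a commutative ring of valuative dimension at most $d$. Let $G$ be a group satisfying the K-theoretic Farrell–Jones conjecture for all coefficient rings $R[t_1,\dots,t_r]$, $r\ge0$. Then $RG$ has property $(W_d)$, and*
$$K_{-d}(RG)\cong\operatorname*{colim}_{G/H,\ H\text{ finite}}K_{-d}(RH),$$
*where the colimit is over the orbit category.*

The hypothesis on $G$ holds for hyperbolic groups, CAT(0) groups and virtually solvable groups, among others [Lü]. The vanishing for $R=\mathbb Z$ goes back to Carter [Ca] and Farrell–Jones [FJ].

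To my knowledge, Theorems A, B and C are new. I make no claim about Noetherian rings that satisfy no polynomial identity.

### Method

We show that a nonzero class would survive over a henselian valuation ring. Over such a ring we enlarge the algebra to one whose K-theory can be computed. The proof of A(1) uses neither pro-cdh descent nor flattening by blow-ups.

Studying negative K-classes on birational modifications is an idea of Kerz and Strunk [KS], and the use of valuation rings follows Kelly and Morrow [KM]. Comparing orders through a conductor square is Bass's method [Ba]. Lemma 1(c) is a form of the Coquand–Lombardi–Roy boundary construction.

## 2. Preliminaries

### K-theory

Fix one of the following two definitions, with $r$ fixed in the second:
$$E^n(A)=K_{-n-1}(A),\qquad\text{or}\qquad E^n(A)=\operatorname{coker}\big(K_{-n}(A)\to K_{-n}(A[t_1,\dots,t_r])\big).$$
Define $E^n(Y,\mathcal A)$ in the same way. Property $(W_d)$ says that $E^n=0$ for $n\ge d$, for every such choice.

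The cokernel is a natural direct summand, so the following standard facts hold for both definitions.

**(K1)** $E^n$ is Morita invariant and commutes with finite products and filtered colimits of rings.

**(K2)** For $n\ge0$, $E^n$ is unchanged by dividing out a nilpotent ideal [Ba], or by replacing a connective dg ring by its $\pi_0$ [BGT, Thm. 9.53].

**(K3)** Suppose $A\to B$ maps an ideal $I$ isomorphically onto an ideal of $B$. For $n\ge0$ there is an exact sequence [Ba, XII.8.3]
$$E^{n-1}(B/I)\to E^n(A)\to E^n(B)\oplus E^n(A/I).$$

**(K4)** If $I,J$ are ideals of $A$ with $IJ=0$, then for $n\ge0$ there is an exact sequence
$$E^{n-1}(A/(I+J))\to E^n(A)\to E^n(A/I)\oplus E^n(A/J).$$
Indeed $(I\cap J)^2=0$, so this follows from (K2) and from (K3) applied to $A/(I\cap J)\to A/J$.

**(K5)** $E^*(-,\mathcal A)$ has Mayer–Vietoris sequences for Zariski and Nisnevich squares of qcqs schemes [TT], [CMNN, Prop. A.15]. With the affine case, this implies that it sends cofiltered limits with affine transition maps to colimits.

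### Valuative dimension

For a commutative domain $R$, $\operatorname{vdim}R$ is the supremum of the ranks of the valuation rings between $R$ and its fraction field. In general, $\operatorname{vdim}R=\sup_{\mathfrak p}\operatorname{vdim}R/\mathfrak p$. The zero ring and the empty scheme have valuative dimension $-1$.

We use the following facts [Ja], [EHIK, §2.3].

- $\dim\le\operatorname{vdim}$, with equality for Noetherian schemes and for valuation rings.
- $\operatorname{vdim}X=\sup_x\operatorname{vdim}\mathcal O_{X,x}$.
- Valuative dimension does not increase under quotients, localizations, or passage from a domain to an overring in its fraction field.
- $\operatorname{vdim}R_{\mathfrak p}+\operatorname{vdim}R/\mathfrak p\le\operatorname{vdim}R$.
- $\operatorname{vdim}R[t]=\operatorname{vdim}R+1$ for $R\ne0$.

**Lemma 1.**

(a) *If $f$ is central in a semiprime ring $A$, then no minimal prime contains $fA+\operatorname{Ann}(f)$.*

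*Now let $R$ be commutative with $\operatorname{vdim}R\le d$, where $d\ge0$, and let $I$ be an ideal.*

(b) *If no minimal prime contains $I$, then $\operatorname{vdim}R/I\le d-1$.*

(c) *The scheme $\operatorname{Spec}((1+I)^{-1}R)\setminus V(I)$ has valuative dimension at most $d-1$.*

*Proof.* (a) Let $P$ be a prime containing this ideal. The set $\{sf^k:s\notin P,\ k\ge0\}$ is an m-system. It does not contain $0$: by semiprimeness, $sf^k=0$ implies $sf=0$, and so $s\in P$. An ideal maximal among those avoiding this set is prime, lies in $P$, and omits $f$. So $P$ is not minimal.

(b) Every prime $\mathfrak p\supset I$ has $\operatorname{vdim}R_{\mathfrak p}\ge1$, so $\operatorname{vdim}R/\mathfrak p\le d-1$.

(c) Every maximal ideal of $(1+I)^{-1}R$ contains $I$. A point $\mathfrak p$ of the given scheme is therefore a nonmaximal prime of $R$, so $\operatorname{vdim}R_{\mathfrak p}\le d-1$. ∎

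We also use **Shirshov's theorem** [MR, §13.8]: a PI algebra over a commutative ring is finite if it has a finite set of generators all of whose monomials are integral.

## 3. Orders over valuation rings

Let $O$ be the ring of a valuation on a division ring, with maximal ideal $\mathfrak m$ and residue division ring $k$.

Finitely generated torsion-free $O$-modules are free. Indeed, dividing a nontrivial relation among minimal generators by a coefficient of least value would make one generator redundant.

**Lemma 2.** *$O$ has property $(W_0)$.*

*Proof.* We adapt Nagata's graded argument for finite presentation over valuation rings. Put $P=O[y_0,\dots,y_m]$. Call a graded right $P$-module *good* if it is finitely generated and $O$-torsion-free. Its graded pieces are then finite free $O$-modules. Write $\bar N=N/N\mathfrak m$.

Let $N$ be good. Lift a minimal graded free cover of $\bar N$ over $k[y_0,\dots,y_m]$ to a map $L\to N$, with $L$ finite graded free. By Nakayama's lemma in each degree, this map is onto.

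Let $N'$ be its kernel. The sequence $0\to N'\to L\to N\to0$ splits over $O$ in each degree. Hence the pieces of $N'$ are finitely generated, and $\bar N'=\ker(\bar L\to\bar N)$. The latter module is finitely generated, since $k[y_0,\dots,y_m]$ is Noetherian. By Nakayama's lemma again, $N'$ is good.

Iterate this construction. By Hilbert's syzygy theorem we reach a good module with zero reduction, which must be zero. So every good module has a finite resolution by finite graded free modules.

Now let $M$ be a finitely generated $O[y_1,\dots,y_m]$-module that is $O$-torsion-free. Let $M_j$ be the $O$-span of the products of fixed generators with monomials of degree at most $j$. Then $\bigoplus_jM_j$ is good, with $y_0$ acting by the inclusions. Inverting $y_0$ and taking degree zero gives a finite free resolution of $M$.

Put $t=(t_1,\dots,t_r)$. Every finitely generated projective module over $O[t][s_1^{\pm1},\dots,s_n^{\pm1}]$ is a localization of such an $M$ over $O[t,s]$. Hence
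$$K_0(O)\to K_0(O[t][s_1^{\pm1},\dots,s_n^{\pm1}])$$
is onto. For $n=0$ this is $K_0$-regularity. For $n\ge1$, Bass's definition presents $K_{-n}(O[t])$ as a quotient of the target by a subgroup containing the image of $K_0(O)$. So $K_{-n}(O[t])=0$. ∎

**Lemma 3.** *Let $V$ be a henselian valuation ring with fraction field $F$. Let $Q$ be a finite-dimensional semisimple $F$-algebra, and $B\subset Q$ a finite $V$-subalgebra. Then $B$ lies in an ind-finite $V$-subalgebra*
$$\Lambda\cong\prod_iM_{r_i}(O_i)$$
*of $Q$, where $O_i$ is the ring of a valuation extending that of $F$ on a finite-dimensional division $F$-algebra. In particular, $\Lambda$ has property $(W_0)$.*

*Proof.* Write $Q=\prod_i\operatorname{End}_{D_i}(U_i)$, where $U_i$ is a right vector space over a division algebra $D_i$. Since $V$ is henselian, its valuation extends to $D_i$ [TW, Ch. 1]. Let $O_i$ be the valuation ring of this extension.

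For $a\in O_i$, the ring $O_i\cap F(a)$ is the unique extension of $V$ to $F(a)$. It is therefore the integral closure of $V$ in $F(a)$. Thus $O_i$ is integral over $V$, and it is ind-finite by Shirshov's theorem.

Choose a basis $(u_{ij})_j$ of $U_i$ and put $L_i=\sum_jBu_{ij}O_i$. This is a finitely generated torsion-free $O_i$-module, so it is free. It spans $U_i$ and is stable under $B$. Take $\Lambda=\prod_i\operatorname{End}_{O_i}(L_i)$. The last assertion follows from Lemma 2 and (K1). ∎

## 4. Proof of Theorem A(1)

We use induction on $d$. For $d=-1$ the scheme is empty and all groups vanish. Fix $n\ge d\ge0$. The induction hypothesis gives:

> **(IH)** $E^{n-1}$ and $E^n$ vanish for every ind-finite algebra over a qcqs scheme of valuative dimension at most $d-1$.

### Step 1. Open covers

*If $\operatorname{vdim}X\le d$ and $X=U_1\cup\dots\cup U_m$ with each $U_i$ affine open, then $E^n(X,\mathcal A)\to\bigoplus_iE^n(U_i,\mathcal A)$ is injective.*

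Put $U_1=\operatorname{Spec}R$ and $W=U_2\cup\dots\cup U_m$. Write $X\setminus W=V(I)\subset U_1$, with $I$ finitely generated. For each $s\in1+I$, the open sets $\operatorname{Spec}R[1/s]$ and $W$ cover $X$.

Put $U'=\operatorname{Spec}(1+I)^{-1}R$. The colimit of the Mayer–Vietoris sequences is an exact sequence
$$E^{n-1}(U'\setminus V(I),\mathcal A)\to E^n(X,\mathcal A)\to E^n(U',\mathcal A)\oplus E^n(W,\mathcal A).$$
The first group vanishes by Lemma 1(c) and (IH). Restriction to $U'$ factors through $U_1$, so induction on $m$ proves the claim.

It now suffices to treat an ind-finite algebra over a commutative ring $R$ with $\operatorname{vdim}R\le d$. By (K2), we may take it to be an ordinary algebra $A$. For a commutative $R$-algebra $S$ put
$$h(S)=E^n(A\otimes_RS).$$
By (K2), it does not matter whether this tensor product is derived. We must show that $h(R)=0$.

### Step 2. Reduction to domains

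*If $\operatorname{vdim}S\le d$, then $h(S)\to\prod_{\mathfrak p}h(S/\mathfrak p)$ is injective.*

Let $\gamma\in h(S)$ be nonzero. By (K1) and Zorn's lemma, there is an ideal maximal among those modulo which $\gamma$ remains nonzero. Divide by it, so that $\gamma$ dies in every proper quotient of $S$. We show that $S$ is then a domain.

The ring $S$ is nonzero, and it is reduced by (K2). Suppose that $f\ne0$ and $J=\operatorname{Ann}(f)\ne0$. By Lemma 1(a) and (b), $\operatorname{vdim}S/(fS+J)\le d-1$. By (K4) and (IH), the map $h(S)\to h(S/f)\oplus h(S/J)$ is injective. This is a contradiction.

### Step 3. Adjoining $x$ or $1/x$

*Let $S$ be a domain with $\operatorname{vdim}S\le d$, and let $x\ne0$ lie in its fraction field. Then $h(S)\to h(S[x])\oplus h(S[1/x])$ is injective.*

Write $x=a/b$ with $a,b\in S$. Let $Y\subset\mathbb P^1_S$ be the Cartier divisor $bT_1=aT_0$, with projection $p:Y\to\operatorname{Spec}S$.

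The functor $Rp_*$ preserves perfect complexes. The sequence $0\to\mathcal O(-1)\to\mathcal O\to\mathcal O_Y\to0$ shows that $Rp_*\mathcal O_Y=S$. By the projection formula, $Rp_*$ is an $S$-linear retraction of $Lp^*$. It remains a retraction with coefficients in $A$. Hence
$$h(S)\to E^n(Y,A)\quad\text{is injective.}\tag{1}$$

The scheme $Y$ is covered by the spectra of
$$S_+=S[T]/(bT-a),\qquad S_-=S[T]/(aT-b).$$
Let $\mathfrak q$ be a prime of $S_+$.

- If $b\in\mathfrak q$, then $a\in\mathfrak q$, and $S_+/\mathfrak q$ is a quotient of $(S/(a,b))[T]$.
- If $b\notin\mathfrak q$, then $S_+/\mathfrak q$ is a quotient of $S[x]$. Indeed, $S_+[1/b]=S[1/b]$, so the kernel of $S_+\to S[x]$ is $b$-power torsion.

Since $\operatorname{vdim}S/(a,b)\le d-1$, we get $\operatorname{vdim}S_+\le d$. By symmetry, $\operatorname{vdim}Y\le d$.

Suppose $\gamma\in h(S)$ dies over both $S[x]$ and $S[1/x]$. It also dies over $S/(a,b)$, by (IH). So it dies over every $S_+/\mathfrak q$, and hence over $S_+$ by Step 2. Likewise it dies over $S_-$. By Step 1 it dies on $Y$, and (1) gives $\gamma=0$.

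### Step 4. Reduction to henselian valuation rings

Suppose that $\gamma\in h(R)$ is nonzero. By Step 2 we may assume that $R$ is a domain, with fraction field $F$.

By (K1) and Zorn's lemma, there is a ring $V$ with $R\subset V\subset F$ that is maximal among those over which $\gamma$ is nonzero. We have $\operatorname{vdim}V\le d$. For $x\in F^\times$, Step 3 and maximality give $x\in V$ or $1/x\in V$. So $V$ is a valuation ring of rank at most $d$.

We claim that $\gamma$ survives over the henselization $V^h$, which is a valuation ring of the same rank. This is clear if $V$ is a field. Otherwise choose $f$ such that $\sqrt{fV}$ is the maximal ideal. Then $V^h$ is the filtered colimit of the étale $V$-algebras $V'$ with $V/f\cong V'/f$. So (K5) gives an exact sequence
$$E^{n-1}(\operatorname{Spec}V^h[1/f],A)\to h(V)\to h(V^h)\oplus h(V[1/f]).$$
The valuation rings $V[1/f]$ and $V^h[1/f]$ have rank at most $d-1$. The claim follows from (IH).

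### Step 5. Henselian valuation rings

By (K1), it remains to prove that $E^n(B)=0$ for a finite algebra $B$ over a henselian valuation ring $V$ of rank at most $d$. Let $F$ now be the fraction field of $V$. For nonzero $c\in V$, (IH) applies to all finite $V/c$-algebras.

The ideals $\operatorname{Ann}_B(c)$ and $cB$ have product zero. By (K4) and (IH), the map $E^n(B)\to E^n(B/\operatorname{Ann}_B(c))$ is injective. Passing to the colimit over $c$, we may assume that $B$ is torsion-free.

The kernel of $B\to Q:=(B\otimes_VF)/\mathrm{rad}$ is then nilpotent. By (K2), we may assume that $B\subset Q$ and $BF=Q$.

Choose $\Lambda\supset B$ as in Lemma 3. It is the filtered union of its finite subalgebras $B'\supset B$. For each such $B'$ there is a nonzero $c\in V$ with $cB'\subset B$. Apply (K3) to the common ideal $cB'$. By (IH), the map $E^n(B)\to E^n(B')$ is injective.

Therefore $E^n(B)$ injects into $E^n(\Lambda)=0$. This proves Theorem A(1). ∎

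## 5. Proof of Theorem A(2)

We use homotopy K-theory $KH=|K(-\times\Delta^\bullet)|$.

Property $(W_d)$ implies that $K_i\to KH_i$ is bijective for $i\le-d$. To see this, note that the cofibre of $K\to K(-\times\Delta^r)$ is $(1-d)$-connective for every $r$, and is zero for $r=0$. The realization of these cofibres is therefore $(2-d)$-connective.

By [We, §§1–2], $KH$ is defined on nonunital rings, sends extensions to fibre sequences, commutes with filtered colimits, and vanishes on nilpotent rings. It therefore vanishes on locally nilpotent rings.

**Lemma 4.** *Let $V$ be a henselian valuation ring of finite rank, and let $B$ be a finite $V$-algebra. If $I$ is an ideal contained in the Jacobson radical $J(B)$, then $KH_i(I)=0$ for $i\le0$.*

*Proof.* We use induction on the rank. In rank zero, $I$ is nilpotent.

Otherwise let $\mathfrak p$ be the height one prime of $V$. Both $V/\mathfrak p$ and $V_{\mathfrak p}$ are henselian, and $\mathfrak p=\mathfrak pV_{\mathfrak p}$. Moreover,
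$$c\in\mathfrak p,\quad 0\ne c'\in V\quad\Longrightarrow\quad c^m\in c'V\ \text{ for large }m.\tag{2}$$

The ring $I/\mathfrak pI$ surjects onto the image of $I$ in $B/\mathfrak pB$, with square-zero kernel. By induction, $KH_i(I/\mathfrak pI)=0$ for $i\le0$. It remains to prove the same for $\mathfrak pI$. We do this for an arbitrary ideal $I$.

Let $F=\operatorname{Frac}V$ and $Q=(B\otimes_VF)/\mathrm{rad}$. The kernel of $\mathfrak pI\to Q$ is locally nilpotent. Indeed, any finitely many of its elements lie in $cB$ for one $c\in\mathfrak p$. For some $k$, their products of length $k$ are torsion, and so are all killed by one $c'\ne0$. By (2), their products of length $k+m$ vanish for large $m$.

The image of $I$ spans an ideal of $Q$, which is a direct factor. Projecting to that factor, we may assume that $B\subset Q$ and $IF=Q$. Localizing at $\mathfrak p$ now leaves $\mathfrak pI$ unchanged. So we may also assume that $V$ has rank one.

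Take $\Lambda\supset B$ as in Lemma 3, and let $B\subset B'\subset\Lambda$ with $B'$ finite. Choose $c\ne0$ with $cB'\subset\mathfrak pI$. Then $cB'$ is an ideal of both $\mathfrak pI$ and $\mathfrak pB'$, and both quotients are locally nilpotent by (2). Thus $KH(\mathfrak pI)\simeq KH(\mathfrak pB')$.

The valuations of the $O_i$ have rank one, so $J(\Lambda)/\mathfrak p\Lambda$ is also locally nilpotent. Taking the colimit over $B'$ gives
$$KH(\mathfrak pI)\simeq KH(\mathfrak p\Lambda)\simeq\operatorname{fib}\big(KH(\Lambda)\to KH(\Lambda/J(\Lambda))\big).$$
By Lemma 2, the last map is bijective on $\pi_i$ for $i\le0$. It is onto on $\pi_1$, because units lift from the residue division rings to the $O_i$. So its fibre has no homotopy in degrees at most $0$. ∎

**Lemma 5.** *Let $B$ be ind-finite over a henselian valuation ring $V$. Then $KH_i(B)=0$ for $i<0$, and $K_0(B)\cong KH_0(B)$.*

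*Proof.* We may assume that $B$ is finite. Intersect $V$ with the relatively algebraically closed subfields of $\operatorname{Frac}V$ that have finite transcendence degree over the prime field. This writes $V$ as a filtered union of henselian valuation rings $V_0$ of finite rank.

Choose module generators $1=b_1,\dots,b_m$ of $B$. For large $V_0$, the module $\sum V_0b_j$ is a finite $V_0$-algebra, and $B$ is the union of these algebras. So we may assume that $V$ has finite rank.

The ring $B/J(B)$ is semisimple. By Lemma 4, $KH_i(B)\cong K_i(B/J(B))$ for $i\le0$. Finally, $K_0(B)\cong K_0(B/J(B))$, because idempotents lift in finite algebras over henselian local rings. ∎

To finish we use three results.

- $KH$ is truncating, meaning that it depends only on $\pi_0$ of a connective dg ring, and $KH(-,\mathcal A)$ satisfies cdh descent [LT, Thm. B.3].
- Henselian valuation rings form a conservative family of points of the cdh site of finitely presented $X$-schemes [GK], [EHIK].
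- The cdh $\infty$-topos of $X$ has homotopy dimension at most $d$ [EHIK, Thm. 2.4.15]. In particular, the global sections of an $m$-connective sheaf of spectra are $(m-d)$-connective.

By Lemma 5, the sheaf $KH(-,\mathcal A)$ is connective, and its zeroth homotopy sheaf is $\mathcal K_0^{\mathcal A}$. Its $1$-connective cover has $(1-d)$-connective global sections. Together with A(1), this gives
$$K_{-d}(X,\mathcal A)\cong KH_{-d}(X,\mathcal A)\cong H^d_{\rm cdh}(X,\mathcal K_0^{\mathcal A}).\qquad∎$$

## 6. PI rings

We recall some structure theory from [MR, §§13.6, 13.8, 13.9].

Every nonzero ideal of a semiprime PI ring contains a nonzero central element (Rowen). If $A$ is a prime PI ring and $F$ is the fraction field of its centre, then $Q=AF$ is a finite-dimensional central simple $F$-algebra (Posner).

For such an $A$, let $T=T(A)\subset F$ be generated by the centre of $A$ and the coefficients of the characteristic polynomials of the elements of $A$, acting on $Q$ by left multiplication. The *trace ring* $TA\subset Q$ has the following properties.

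- **(T1)** $A$ and $TA$ have a common nonzero ideal (Razmyslov).
- **(T2)** $TA$ is ind-finite over $T$, by the theorems of Cayley–Hamilton and Shirshov.
- **(T3)** If $A$ is finitely generated over a commutative Noetherian ring, then $T$ is Noetherian.

**Definition 6.** For a PI ring $A$, put
$$v(A)=\sup_{P\text{ prime}}\big(\operatorname{ht}P+\operatorname{vdim}T(A/P)\big),\qquad v(0)=-1.$$

If $A$ is commutative, then $T(A/P)=A/P$, and the facts in §2 give $v(A)=\operatorname{vdim}A$. In general $v(A/I)\le v(A)$. If $v(A)\le d$ with $d\ge0$ and no minimal prime contains $I$, then $v(A/I)\le d-1$, because all heights drop.

**Theorem 7.** *Every PI ring $A$ with $v(A)\le d$ has property $(W_d)$.*

*Proof.* We use induction on $d$, starting with the zero ring. Suppose that $n\ge d\ge0$ and that $\gamma\in E^n(A)$ is nonzero. By Zorn's lemma, we may assume that $\gamma$ dies in every proper quotient of $A$. By (K2), $A$ is semiprime.

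Suppose that $A$ is not prime. By Rowen's theorem, there is a central $f\ne0$ with $J=\operatorname{Ann}(f)\ne0$. Lemma 1(a) gives $v(A/(fA+J))\le d-1$. By (K4) and induction, $\gamma$ survives in $A/fA$ or in $A/J$. This is a contradiction, so $A$ is prime.

We have $\operatorname{vdim}T\le d$. Let $I$ be a common nonzero ideal of $A$ and $TA$, and choose a nonzero central $c\in I$. Then $TA$ is ind-finite over $T$, and $TA/I$ is ind-finite over $T/c$. Since $\operatorname{vdim}T/c\le d-1$, Theorem A gives
$$E^n(TA)=0,\qquad E^{n-1}(TA/I)=0.$$
By (K3), the map $E^n(A)\to E^n(A/I)$ is injective. This is again a contradiction. ∎

Theorem B follows from Theorem 7 and the next lemma.

**Lemma 8.** *For the rings in Theorem B, $v(A)=\dim A$.*

*Proof.* Clearly $v(A)\ge\dim A$. The hypotheses pass to quotients, and $\operatorname{ht}P+\dim A/P\le\dim A$. So it suffices to prove $\operatorname{vdim}T\le\dim A$ when $A$ is prime.

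We make two observations. First, primes contract to primes along ring extensions generated by central elements.

Second, let a prime ring $B$ be ind-finite over a central subring $C$. Then every chain of primes of $C$ starting at $0$ lifts to $B$. Indeed, suppose that $P$ lies over $\mathfrak p$ and that $\mathfrak p\subset\mathfrak p'$. The determinant trick in finite subalgebras of $B/P$ gives $(P+\mathfrak p'B)\cap C=\mathfrak p'$. An ideal containing $P+\mathfrak p'B$ and maximal among those avoiding $C\setminus\mathfrak p'$ is then a prime over $\mathfrak p'$.

*The Noetherian case.* For one-sided Noetherian PI rings, $\dim$ equals the Gabriel–Rentschler dimension, and so $\dim A[X]=\dim A+1$ [MR, §§6.4, 6.5, 13.6].

For $x\in F$, the ring $A[x]\subset Q$ is a proper prime quotient of the prime ring $A[X]$. Hence $\dim A[x]\le\dim A$. Iterating gives $\dim A[x_1,\dots,x_\ell]\le\dim A$ for any $x_i\in F$.

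Let $V\supset T$ be a valuation ring of $F$, with a chain of primes $0=\mathfrak p_0\subsetneq\dots\subsetneq\mathfrak p_\ell$. The prime ring $VA$ is ind-finite over $V$, so the chain lifts to $VA$. Choose $x_i\in\mathfrak p_i\setminus\mathfrak p_{i-1}$. The lifted chain contracts to a strict chain of primes in $A[x_1,\dots,x_\ell]$. Thus $\ell\le\dim A$.

*The finitely generated case.* By (T3), $\operatorname{vdim}T=\dim T$. Choose a nonzero central $c\in A$ with $cTA\subset A$. Take a chain $0=\mathfrak p_0\subsetneq\dots\subsetneq\mathfrak p_\ell$ in $T$, with $\ell\ge1$.

We may assume that $c\notin\mathfrak p_{\ell-1}$. Indeed, suppose that $c\notin\mathfrak p_{i-1}$ and $i<\ell$. Since $T$ is Noetherian, infinitely many primes of height one over $\mathfrak p_{i-1}$ lie in $\mathfrak p_{i+1}$. Only finitely many of them contain $c$, so we can replace $\mathfrak p_i$ by one that does not.

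Lift the chain to primes $P_i$ of $TA$. If $y\in P_i\setminus P_{i-1}$, then $cy\in(A\cap P_i)\setminus P_{i-1}$. So the contracted chain in $A$ is strict, and $\ell\le\dim A$. ∎

## 7. Twisted Nil groups and group rings

For an automorphism $\alpha$ of a ring $A$, let $C=A_\alpha[u,u^{-1}]$ be the skew Laurent ring. Let $C_\pm$ be the subring generated by $A$ and $u^{\pm1}$, and put
$$NK^\pm(A,\alpha)=\operatorname{fib}\big(K(C_\pm)\to K(A)\big).$$
The twisted Bass–Heller–Swan theorem [LS] states that
$$K(C)\simeq K(A)_{h\mathbb Z}\oplus NK^+(A,\alpha)\oplus NK^-(A,\alpha),\tag{3}$$
where the first summand is the mapping torus of $\alpha$.

**Proposition 9.** *Let $\operatorname{vdim}R\le d$. Let $A$ be a finite $R$-algebra, and $\alpha$ an $R$-algebra automorphism of finite order. Then $NK^\pm_{-n}(A[t_1,\dots,t_r],\alpha)=0$ for all $n\ge d$ and $r\ge0$.*

*Proof.* We combine a Horrocks-type argument with the Swan–Weibel homotopy. By symmetry it suffices to treat $NK^+$.

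Suppose $\alpha^m=1$ and put $w=u^{-m}$. Then $w$ is central, and $C_-$ is finite over $R[w]$. Put $\Sigma=1+wR[w]$ and $B=\Sigma^{-1}C$. The ring $B$ is finite over $\Sigma^{-1}R[w,w^{-1}]$, which has valuative dimension at most $d$ by Lemma 1(c). By Theorem A, $B$ has property $(W_d)$.

Let $t$ be any finite set of variables. Zariski descent over $R[w]$, as in Step 1, gives an exact sequence
$$K_{-n}(C_-[t])\to K_{-n}(C[t])\oplus K_{-n}(\Sigma^{-1}C_-[t])\to K_{-n}(B[t]).$$
So a class of $K_{-n}(C[t])$ that dies over $B[t]$ comes from $C_-[t]$. By (3), such a class has zero $NK^+$-component. Hence
$$NK^+_{-n}(A[t],\alpha)\to K_{-n}(B[t])\quad\text{is injective.}\tag{4}$$

Let $\xi\in NK^+_{-n}(A[t],\alpha)$. The substitution $u\mapsto su$ gives a class $\eta\in NK^+_{-n}(A[t,s],\alpha)$ with $\eta|_{s=0}=0$ and $\eta|_{s=1}=\xi$.

Since $B$ has property $(W_d)$, evaluation at $s=0$ is injective on $K_{-n}(B[t,s])$. So $\eta$ dies over $B[t,s]$. By (4) for the variables $(t,s)$, we get $\eta=0$, and therefore $\xi=0$. ∎

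*Proof of Theorem C.* Put $R'=R[t_1,\dots,t_r]$. For a family $\mathcal F$ of subgroups of $G$, put
$$\mathbf H(\mathcal F)=\operatorname*{hocolim}_{G/H,\ H\in\mathcal F}K(R'H).$$
Let $\mathrm{Fin}$ and $\mathrm{VCyc}$ be the families of finite and of virtually cyclic subgroups. Let $\mathrm{Fbc}$ consist of the finite subgroups and those of the form $H\rtimes\mathbb Z$ with $H$ finite. We use three facts.

- $\mathbf H(\mathrm{VCyc})\simeq K(R'G)$. This is the hypothesis on $G$.
- $\mathbf H(\mathrm{Fbc})\simeq\mathbf H(\mathrm{VCyc})$, by [DQR].
- $\mathbf H(\mathrm{Fin})\to\mathbf H(\mathrm{VCyc})$ is injective on homotopy groups, by [Bar].

The cofibre of $\mathbf H(\mathrm{Fin})\to\mathbf H(\mathrm{Fbc})$ is a homotopy colimit of the cofibres of the finite-subgroup assembly maps of the groups $\Gamma\in\mathrm{Fbc}$. For finite $\Gamma$ this cofibre is zero. For $\Gamma=H\rtimes_\alpha\mathbb Z$, it is $NK^+(R'H,\alpha)\oplus NK^-(R'H,\alpha)$ by (3).

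By Proposition 9, all these cofibres are $(1-d)$-connective. It follows that
$$\pi_{-n}\mathbf H(\mathrm{Fin})\cong K_{-n}(R'G)\qquad\text{for }n\ge d.$$

For finite $H$, Theorem A shows that $K(R'H)$ is $(-d)$-connective and that $K_{-d}(R'H)=K_{-d}(RH)$. So the left side is zero for $n>d$, and equals $\operatorname{colim}K_{-d}(RH)$ for $n=d$. These identifications are compatible with $R\to R'$, which proves all the assertions. ∎
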